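# Discounted-sum automata are undecidable for every non-Pisot discount factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** Filiot, Gentilini and Raskin proved that realizability is undecidable for functional weighted automata with the sum, average and ratio measures, and left the discounted sum open. We prove that it is undecidable for every fixed rational discount factor $\lambda$ not of the form $1/n$, even for unambiguous automata. For the same factors, universality, inclusion and equivalence of nondeterministic discounted-sum automata are undecidable, on finite and on infinite words. More generally, for any real $\lambda\in(0,1)$, these problems are decidable exactly when $1/\lambda$ is a Pisot number. We also prove undecidability for multi-objective and imperfect-information discounted-sum games.

## 1. Problems and results

### Definitions

Fix $\lambda\in(0,1)$ and put $\beta=1/\lambda$. A *Pisot number* is a real algebraic integer greater than 1 whose other conjugates have modulus less than 1. The rational Pisot numbers are $2,3,4,\dots$

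A *$\lambda$-automaton* is a nondeterministic finite automaton with one initial state and an integer weight on each transition. A run with weights $a_0,a_1,\dots$ has value $\sum_i\lambda^ia_i$.

For a nonempty finite word $z$, let $A(z)$ be the maximum value of an accepting run on $z$. For an infinite word, take the maximum over all infinite runs, which is attained by compactness. If there is no such run, $A(z)=-\infty$ and $z$ is outside the domain.

An automaton is

- *functional* if all accepting runs on a word have the same value;
- *unambiguous* if each word has at most one accepting run, which implies functional;
- *complete* if every state is accepting and has a transition on every letter.

The *union* of automata is their disjoint union, with a new initial state carrying copies of all their initial transitions. It computes the pointwise maximum and preserves completeness. We write $Z$ for the complete one-state automaton with all weights 0.

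**Realizability** [FGR15]. Players $I$ and $O$ alternately choose letters from disjoint alphabets, and $I$ starts. Player $O$ can end the game by playing $\dashv$. She wins if the play is a finite word $z$ with $A(z)>\nu$, for a given rational $\nu\ge0$. Does she have a winning strategy?

**Inclusion and equivalence.** Is $A(z)\le B(z)$ for all $z$? Is $A(z)=B(z)$ for all $z$?

**The problems $E^{<}$, $E^{\le}$, $E^{=}$.** Is there a word $z$ in the domain with $A(z)<0$, with $A(z)\le0$, or with $A(z)=0$, respectively? The first two are the complements of the two universality problems. The third is the exact-value problem.

### Best previous results

Filiot, Gentilini and Raskin [FGR15, Theorems 5.1 and 5.2] prove that realizability is undecidable for functional sum, average and ratio automata, and is in NP ∩ coNP for deterministic discounted-sum automata. They leave functional discounted-sum automata open. They also decide inclusion when the right-hand automaton is functional, and leave general discounted-sum inclusion open.

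The comparison problems for discounted-sum automata go back to Chatterjee, Doyen and Henzinger [CDH10]. The main later results are these.

- Boker and Henzinger [BH14] prove decidability for complete automata with $\lambda=1/n$. Boker [B24] extends the study to real factors, where the Pisot numbers take the role of the integers.
- Boker, Henzinger and Otop [BHO15] relate the problems to the target discounted-sum problem, which is still open [BGRRV26].
- Boker and Hefetz [BHe23] prove undecidability when different transitions may have *different* discount factors. Their simulation relies on that feature.
- For a single rational factor, Boker [B26] studies the six problems $E^{<},E^{\le},E^{=}$ on finite and infinite words, with the opposite sign convention. He records in December 2026 that none is known to be decidable or undecidable.

Table 1 of [FGR15] has the entry "P" for non-strict universality of nondeterministic discounted-sum automata. The corresponding theorem covers only functional automata, and the text calls the general problem open.

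### New results

In the following three theorems, $\lambda\in(0,1)$ is any fixed real such that **$1/\lambda$ is not a Pisot number**. This includes every rational $\lambda$ not of the form $1/n$, for example $2/3$.

**Theorem 1.** *Realizability with threshold 0 is undecidable for functional $\lambda$-automata. This holds even for unions of 18 deterministic automata with pairwise disjoint domains.*

**Theorem 2.** *The following problems are undecidable.*

1. *For complete $\lambda$-automata on finite words: $E^{<}$, $E^{\le}$, $E^{=}$, inclusion and equivalence.*
2. *For complete $\lambda$-automata on infinite words: $E^{<}$, inclusion and equivalence.*
3. *For $\lambda$-automata on infinite words that are complete except for one missing transition: $E^{\le}$ and $E^{=}$.*

*Inclusion is undecidable even when the left-hand automaton is $Z$.*

A *$k$-objective game* is a turn-based game between Eve and Adam on a finite graph with edge weights in $\mathbb Z^k$. The payoff of an infinite play is its vector of $\lambda$-discounted sums. Strategies are pure and may use arbitrary memory. Multi-objective and imperfect-information discounted-sum games are both listed as open in the conclusion of [FGR15].

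**Theorem 3.** *Let $\rhd$ be either $>$ or $\ge$. It is undecidable whether Eve can ensure that every coordinate of the payoff is $\rhd\,0$ in a game with at most 34 objectives. The same holds with a single objective if Eve has imperfect information.*

The hypothesis on $\lambda$ in Theorems 1 and 2 is optimal. Section 8 shows that all their problems are decidable when $1/\lambda$ is Pisot.

### The idea

Discounting appears to prevent counting, because a late letter cannot offset an early one. However, a long early block of weights can almost cancel itself. When $\beta$ is not Pisot, the small remainder can be steered with arbitrary precision.

If we choose the blocks of a word from last to first, all of them can therefore approximate prescribed real numbers at one common scale. Homogeneous strict inequalities are insensitive to the scale and to small errors, and they suffice to simulate a counter machine.

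The outer scheme, in which one party writes a computation and another challenges it, is standard [DDGRT10, ABK11, FGR15]. For rational $\lambda$, the only external result needed for Theorems 1–3 is the undecidability of halting for two-counter machines [M67].

## 2. Dense digit systems

**Lemma 4.** *If $\beta>1$ is not Pisot, there is an integer $m\ge1$ such that*

$$Y=\Big\{\sum_{i=0}^{n}a_i\beta^i:\ n\ge0,\ a_i\in\{-m,\dots,m\}\Big\}$$

*is dense in $\mathbb R$.*

This is known. Feng [F16, Theorem 1.1], completing work of Drobot, Bugeaud, Erdős–Komornik and Akiyama–Komornik, proves that $Y$ is dense if and only if $\beta<m+1$ and $\beta$ is not Pisot. For rational $\beta$, here is a direct proof by rational-base numeration (cf. [AFS08]).

*Proof for rational $\beta$.* Write $\beta=p/q$ in lowest terms, with $p>q\ge2$, and take $m=p-1$. We have $0\in Y$ and $Y=-Y$. Also, if $x'\in Y$ and $a\in\{0,\dots,p-1\}$, then $a+\beta x'\in Y$.

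For an integer $x\ge1$, let $a=x\bmod p$. Then $x'=q(x-a)/p$ is an integer in $[0,x)$, and $x=a+\beta x'$. By induction and symmetry, $\mathbb Z\subseteq Y$.

For $x=n/q^k$ with $k\ge1$, choose $a\in\{0,\dots,p-1\}$ with $aq^k\equiv n\pmod p$. Then $x=a+\beta x'$, where

$$x'=\frac{(n-aq^k)/p}{q^{k-1}}$$

has an integer numerator. By induction on $k$, $Y$ contains the dense set $\mathbb Z[1/q]$. ∎

Until Section 8, assume that $\beta$ is not Pisot and fix such an $m$.

A *digit system* consists of a number $\mu\in(0,1)$ and a finite set $D$ of digits, each digit $d$ having a real value $[d]$. It is *dense* if the finite sums $\sum_{i=0}^{k}[d_i]\mu^{-i}$ are dense in $\mathbb R$. We use two systems.

- **Single steps:** $\mu=\lambda$, $D=\{-m,\dots,m\}$ and $[a]=a$. The sums form $Y$.
- **Double steps:** $\mu=\lambda^2$, $D=\{-m,\dots,m\}^2$ and $[(a,b)]=a+\lambda b$. The sums form $\lambda Y$, because $(a+\lambda b)\beta^{2i}=\lambda(b\beta^{2i}+a\beta^{2i+1})$.

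Both systems are dense. The second is for games, where a round takes two steps.

## 3. Counter machines as strict linear inequalities

A *program* over a finite set of real registers is a finite directed graph with a start vertex and a distinct target vertex. Each edge is labelled by one of:

- a *guess* $r:=*$, which gives register $r$ an arbitrary real value and leaves the others unchanged;
- a *test* $\ell>0$, which changes nothing and requires the homogeneous linear form $\ell$ to be positive on the current registers.

A path from start to target is *feasible* if, starting with all registers 0, the guesses can be made so that all tests hold.

**Lemma 5.** *There is a set $\Phi$ of 17 linear forms in six registers, with coefficients in $\{-1,0,1\}$, with the following property. From a two-counter machine $M$, one can compute a program with tests from $\Phi$ that has a feasible path if and only if $M$ halts. Every vertex other than the target has an outgoing edge.*

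*Proof.* The machine is deterministic, and its counters $c_1,c_2$ start at 0. Each instruction other than the halting one either increments a counter, or branches on whether a counter is zero and decrements it if it is not.

The registers are a unit $u$, a scratch register $y$, and $r_{i,s}$ for $i\in\{1,2\}$ and $s\in\{+1,-1\}$. The program begins with $u:=*;\ u>0$ and never changes $u$ again. It then follows the control graph of $M$, with the halting instruction as target.

To add $\delta\in\{+1,-1\}$ to $c_i$, it executes the following for each of the two signs $s$:

$$y:=*;\qquad y-r_{i,s}-s\delta u>0;\qquad r_{i,s}:=*;\qquad r_{i,s}-y>0. \tag{1}$$

The branch "$c_i=0$" is guarded by the test $u-r_{i,+1}>0$. The branch "$c_i\ne0$" is guarded by $-r_{i,-1}>0$, followed by the decrement. Altogether there are $1+12+4=17$ forms.

Consider a feasible path. We show by induction that it follows the true run of $M$, and that between instructions

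$$r_{i,s}\ge s\,c_i\,u\qquad\text{for all } i,s. \tag{2}$$

This holds initially. The commands (1) raise $r_{i,s}$ by more than $s\delta u$, so they preserve (2). If the zero branch is taken, then $c_iu\le r_{i,+1}<u$, so $c_i=0$. If the other branch is taken, then $-c_iu\le r_{i,-1}<0$, so $c_i>0$. The path reaches the target, so $M$ halts.

Conversely, suppose $M$ halts after $T$ instructions. Put $u=1$ and $\eta=1/(2T+1)$. In (1), guess $y=r_{i,s}+s\delta+\eta$ and then $r_{i,s}=y+\eta$. Both tests in (1) hold.

Each such update raises the excess $r_{i,s}-sc_i$ by $2\eta$, so between instructions the excess lies in $[0,1)$. Hence $r_{i,+1}<1$ when $c_i=0$, and $r_{i,-1}<0$ when $c_i\ge1$. The branch tests hold as well. ∎

From now on, fix $M$ and its program. The constructions below depend on $\lambda$ only through finitely many integers that do not depend on $M$. They are therefore computable from $M$ for every fixed real $\lambda$.

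## 4. The simulation lemma

Fix a dense digit system $(\mu,D)$. Let $\Gamma$ be the alphabet consisting of the edges of the program and the *digit letters* $(r,d)$, where $r$ is a register and $d\in D$.

A *code* is a word

$$w=e_1B_1e_2B_2\cdots e_NB_N$$

such that:

- $e_1\cdots e_N$ is a path from start to target;
- $B_t$ is empty if $e_t$ is a test;
- $B_t\in(\{r\}\times D)^*$ if $e_t$ is the guess $r:=*$.

A deterministic finite automaton recognises the codes by remembering the last edge.

Define $g:\Gamma\to\mathbb R^6$ as follows. For an edge $e$, let $g(e)=0$. For a digit letter, $g(r,d)$ has entry $[d]$ in coordinate $r$ and 0 elsewhere. For a word $w=w_0\cdots w_{n-1}$, put

$$X_j=\sum_{i<j}\mu^i g(w_i)\qquad(0\le j\le n).$$

A code of length $n$ is

- *valid* if $\ell(X_j)>0$ whenever $w_{j-1}$ is an edge labelled $\ell>0$;
- *small* if $|\ell(X_n)|<\mu^n$ for all $\ell\in\Phi$.

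**Lemma 6.** *If a valid code exists, then $M$ halts. If $M$ halts, then a code exists that is both valid and small.*

*Proof.* Given a valid code, let $v_0=0$ and let $v_t$ be the vector $X_j$ at the end of $e_tB_t$. If $e_t$ is a guess, then $v_t$ differs from $v_{t-1}$ only in the guessed register. If $e_t$ is a test, then $v_t=v_{t-1}$ and the test holds. So the path is feasible, and $M$ halts by Lemma 5.

Now suppose $M$ halts. Take a feasible path $e_1\cdots e_N$, with successive register vectors $v_0=0,v_1,\dots,v_N$. The tests are homogeneous, so after multiplying all $v_t$ by a positive constant we may assume

$$|\ell(v_N)|<1\qquad\text{for all }\ell\in\Phi.$$

These inequalities and the tests along the path are finitely many strict inequalities. Choose $\varepsilon>0$ such that all of them remain true when each $v_t$ is moved by at most $N\varepsilon$ in the maximum norm.

We choose the blocks in the order $B_N,B_{N-1},\dots,B_1$. If $e_t$ is a test, then $B_t$ is empty. Otherwise $e_t$ guesses a register $r$. Let $\Delta$ be the $r$-coordinate of $v_t-v_{t-1}$. The length

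$$h=|e_{t+1}B_{t+1}\cdots e_NB_N|$$

is already determined. By density, there are digits $d_0,\dots,d_k$ with

$$\Big|\mu^{-h-1}\sum_{i=0}^{k}[d_i]\mu^{-i}-\Delta\Big|<\varepsilon. \tag{3}$$

Set $B_t=(r,d_k)\cdots(r,d_1)(r,d_0)$.

Let $n$ be the length of the finished code. The letter $(r,d_i)$ of $B_t$ is at position $n-h-1-i$. So the contribution of $B_t$ to coordinate $r$ is

$$\mu^n\cdot\mu^{-h-1}\sum_{i=0}^{k}[d_i]\mu^{-i}.$$

The factor $\mu^n$ is the same for all blocks. By (3), for $j=|e_1B_1\cdots e_tB_t|$ we have

$$\|\mu^{-n}X_j-v_t\|_\infty\le N\varepsilon.$$

By the choice of $\varepsilon$ and homogeneity, the code is valid. Taking $t=N$ shows that it is small. ∎

## 5. Realizability: proof of Theorem 1

Use double steps. Player $I$ has the letters $\mathsf{go}$ and $\mathsf{check}$. Player $O$ has the letters $\Gamma\cup\{\dashv\}$. A finite play has the form

$$i_0\,w_0\,i_1\,w_1\cdots i_{n-1}\,w_{n-1}\,i_n\dashv .$$

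A *challenge of $\ell$* is an occurrence of $\mathsf{check}$ immediately after an edge labelled $\ell>0$. Other occurrences of $\mathsf{check}$ are treated like $\mathsf{go}$.

We define 18 deterministic automata on such plays. Their states also record whose turn it is.

- $A_0$ accepts if there is no challenge and $w_0\cdots w_{n-1}$ is a code. It has weight 1 on $\dashv$ and 0 elsewhere, so all its values are positive.
- For $\ell\in\Phi$, the automaton $A_\ell$ accepts if $i_n$ is a challenge of $\ell$ and there is no earlier challenge. Let $\ell_r$ be the coefficient of register $r$ in $\ell$. A digit letter $(r,(a,b))$ has weight $\ell_ra$, and the following input letter has weight $\ell_rb$, which is remembered in the state. All other weights are 0.

The letter $w_j$ is at position $2j+1$. Hence a play accepted by $A_\ell$ has value

$$\sum_{j<n}\lambda^{2j+1}\ell(g(w_j))=\lambda\,\ell(X_n). \tag{4}$$

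The 18 domains are pairwise disjoint, so the union $A$ is unambiguous. We show that $O$ wins with threshold 0 if and only if $M$ halts.

Suppose $M$ halts. Player $O$ spells out a valid code, and plays $\dashv$ as soon as she is challenged or the code is exhausted. If she is challenged, the value is positive by (4) and validity. Otherwise $A_0$ accepts the play. So she wins.

Conversely, fix a winning strategy for $O$. Against an opponent who always plays $\mathsf{go}$, it produces a finite play accepted by $A_0$. Its output letters before $\dashv$ therefore form a code $w$.

Suppose $w_{j-1}$ is labelled $\ell>0$. Against the inputs $\mathsf{go}^j\,\mathsf{check}$, the strategy produces the same letters $w_0\cdots w_{j-1}$ and is then challenged. The only accepted continuation is $\dashv$, which gives the value $\lambda\ell(X_j)$. The strategy wins, so $\ell(X_j)>0$. Thus $w$ is valid, and $M$ halts by Lemma 6. ∎

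## 6. Universality, inclusion and equivalence: proof of Theorem 2

Use single steps and the alphabet $\Gamma\cup\{\#\}$. A *sink* is a state whose only transitions are loops of weight 0, one for every letter. All states in this section are accepting.

Let $A$ be the union of the following complete automata, each with its own sink.

- The *syntax component* is deterministic. It has weight 0 until the first $\#$. On that letter it moves to its sink, with weight $-1$ if the preceding word is a code and weight 0 otherwise.
- For each $\ell\in\Phi$, the *$\ell$-component* has an initial state $q_\ell$ and a sink. Each $\gamma\in\Gamma$ labels a loop on $q_\ell$ with integer weight $-\ell(g(\gamma))$. Each program edge labelled $\ell>0$ also labels a transition from $q_\ell$ to the sink, with weight 0. The letter $\#$ leads from $q_\ell$ to the sink with weight $-1$.

**Lemma 7.** *If $M$ does not halt, then $A(z)\ge0$ for every finite or infinite word $z$. If $M$ halts, there is a word $w$ such that $A(w\#z')=A(w\#)<0$ for every finite or infinite word $z'$.*

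*Proof.* Suppose $M$ does not halt. If $z$ has no prefix $w\#$ with $w$ a code, then the syntax component gives the value 0. If it has such a prefix, then $w$ is invalid by Lemma 6. So some $w_{j-1}$ is labelled $\ell>0$ while $\ell(X_j)\le0$. The run that leaves $q_\ell$ on this letter has value $-\ell(X_j)\ge0$.

Suppose $M$ halts, and let $w$ be a valid small code of length $n$. After $w\#$, all runs are in sinks, so their values no longer change. There are finitely many runs, and their values are:

- $-\lambda^n$, in the syntax component;
- $-\ell(X_j)$, for a run leaving $q_\ell$ on a test letter $w_{j-1}$;
- $-\ell(X_n)-\lambda^n$, for the run leaving $q_\ell$ on $\#$.

The first is negative. The second is negative by validity, and the third by smallness. ∎

**$E^{<}$, inclusion and equivalence.** By Lemma 7, on both finite and infinite words,

$$M\text{ does not halt}\iff A(z)\ge0\text{ for all }z\iff Z\le A\iff A\equiv A\cup Z.$$

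This proves part 2 and the corresponding claims of part 1.

The remaining claims follow from small modifications of $A$. Reductions among these variants are the subject of [B26]; we give direct constructions.

**$E^{\le}$ and $E^{=}$ on finite words.** The weights of $A$ have absolute value at most $m$. Fix an integer $K$ with

$$1-K\lambda\le-\frac{m\lambda}{1-\lambda}.$$

Form $A'$ by adding to $A$ a state $f$ and a new sink. For each state $q$ of $A$ and each letter $\sigma$, add a $\sigma$-transition from $q$ to $f$. Its weight is one more than the largest weight of a $\sigma$-transition of $A$ from $q$. Every letter leads from $f$ to the new sink with weight $-K$. The automaton $A'$ is complete.

The best run on $z$ that enters $f$ on the last letter has value $A(z)+\lambda^{|z|-1}$.

Now consider a run entering $f$ at an earlier position $i$. Compare it with a run of $A$ that has the same first $i$ transitions, then takes a transition of largest weight, and continues arbitrarily. Let $v$ be the value of the latter run after position $i$. The former has total value $v+\lambda^i(1-K\lambda)$, while the latter has total value at least $v-m\lambda^{i+1}/(1-\lambda)$. By the choice of $K$, the former has value at most $A(z)$. Therefore

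$$A'(z)=A(z)+\lambda^{|z|-1}.$$

If $M$ does not halt, then $A'$ is positive on every finite word. If $M$ halts, then $A'(w\#^k)<0$ for large $k$. So $E^{\le}$ is undecidable. The union $A'\cup Z$ has value 0 exactly where $A'\le0$, so $E^{=}$ is undecidable too. This proves part 1.

**$E^{\le}$ and $E^{=}$ on infinite words.** Add to $A$ a letter $\diamond$ and a new sink, reached on $\diamond$ from every old state with weight 1. If $y$ contains no $\diamond$, the word $y\diamond z'$ now has value $A(y)+\lambda^{|y|}$. Here $A(y)$ is read as 0 when $y$ is empty.

Take the union with the following two-state automaton. Its initial state moves to a state $s$ on every letter, with weight 1. The state $s$ has loops of weight 0 on all letters except $\diamond$, and no transition on $\diamond$. Call the union $A''$. It has exactly one missing transition, and every word has a run.

If $M$ does not halt, words without $\diamond$ have value at least 1, and all other words have positive value. If $M$ halts, then $A''(w\#^k\diamond^\omega)<0$ for large $k$, because the two-state automaton has no run on that word. Thus $E^{\le}$ for $A''$, and $E^{=}$ for $A''\cup Z$, are each equivalent to halting. This proves part 3. ∎

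**End markers.** The finite-word results also hold in the format of [FGR15], where words end with $\dashv$. Add transitions of weight 0 on $\dashv$ from all non-initial states to a new state, and make it the only accepting state. This preserves values once the initial state has no incoming transitions, as the union construction ensures.

## 7. Games: proof of Theorem 3

Use double steps. The two comparisons use the same basic arena, with the roles of the players exchanged.

### The arena

In each round, *Prover* chooses a letter of $\Gamma$ and then *Checker* moves. Prover may choose an edge leaving the current program vertex. If the last edge chosen was a guess $r:=*$, Prover may also choose a digit letter for $r$.

Coordinates are indexed by linear forms $\varphi\in\Phi\cup-\Phi$. A digit letter $(r,(a,b))$ gives weight $\varphi_ra$ to Prover's move and weight $\varphi_rb$ to Checker's next move, whichever move that is. The moves of all other rounds have weight 0. After $n$ rounds, coordinate $\varphi$ has therefore accumulated $\varphi(X_n)$.

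There are two ways to reach a sink with weight 0.

- If the letters so far form a code, Prover may *finish with a vector $c$* instead of starting a new round. This is an edge of weight $c$ to the sink.
- Checker may *exit with a vector $c$* instead of returning the play to Prover. This move leads to a vertex whose only edge has weight $c$ and goes to the sink.

The permitted vectors $c$ are specified below. Put $h_n(\varphi)=\mu^{-n}\varphi(X_n)$. If the play finishes or exits after $n$ letters, the payoff in coordinate $\varphi$ is

$$\mu^n\big(h_n(\varphi)+c_\varphi\big). \tag{5}$$

We have $|\varphi(g(\gamma))|\le2m$ for every letter $\gamma$. Fix integers

$$C\ge1+\frac{2m}{1-\mu},\qquad C'\ge\frac{C+2m}{\mu}.$$

Along a small code of length $n$, for all $j\le n$ and all $\varphi$,

$$|h_j(\varphi)|\le\mu^{-j}\Big(|\varphi(X_n)|+2m\sum_{i=j}^{n-1}\mu^i\Big)<C. \tag{6}$$

Along any word, $h_{j+1}(\varphi)=\big(h_j(\varphi)+\varphi(g(w_j))\big)/\mu$. Hence

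$$|h_j(\varphi)|<C\ \Longrightarrow\ |h_{j+1}(\varphi)|<C'. \tag{7}$$

### Strict thresholds

Eve is Prover. Use the 17 coordinates in $\Phi$ and one extra coordinate for the zero form. Finishing has $c=C$ in all coordinates. After a test $\ell>0$, Checker may exit with $c_\ell=0$ and $c=C$ in all other coordinates. There are no other exits.

If $M$ halts, Eve plays a valid small code and finishes. By (5), (6) and validity, all coordinates are positive, whether or not Checker exits.

Conversely, fix a winning strategy and let Checker never exit. The extra coordinate forces Eve to finish, so she plays a code. Checker could have exited after any of its tests, so the code is valid by (5). Thus Eve wins if and only if $M$ halts.

### Non-strict thresholds

Eve is Checker. Use all 34 coordinates in $\Phi\cup-\Phi$. Finishing has $c=-1$ in all coordinates. Eve has two kinds of exit.

- *Overflow:* after any letter and for any $\varphi$, she may exit with $c_\varphi=-C$ and $c=C'$ elsewhere.
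- *Failed test:* after a test $\ell>0$, she may exit with $c_{-\ell}=0$ and $c=C'$ elsewhere.

Suppose $M$ halts. Adam plays a valid small code and finishes. An overflow exit loses by (5) and (6). A failed-test exit loses by validity. If Eve does not exit, the payoffs in two opposite coordinates have a negative sum, so she loses again.

Suppose $M$ does not halt. Eve waits for the first $n$ such that, after $n$ letters, either $h_n(\varphi)\ge C$ for some $\varphi$, or the last letter is a test $\ell>0$ with $\ell(X_n)\le0$. She then takes the corresponding exit, whose distinguished coordinate is nonnegative by (5).

The coordinates come in opposite pairs, so $|h_{n-1}(\varphi)|<C$ for every $\varphi$. By (7), all the other coordinates are nonnegative too.

Adam cannot finish before Eve exits, because every code is invalid. If she never exits, then $|\varphi(X_n)|<C\mu^n$ for all $n$ and $\varphi$, so the payoff is the zero vector. Thus Eve wins if and only if $M$ does not halt.

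### Imperfect information

In either game, add an initial move of weight 0 in which Adam secretly chooses a coordinate. Play continues in a copy of the arena that carries only the weights of that coordinate. Eve observes all later moves but cannot distinguish the copies. Her strategy must be the same in all copies, so it wins exactly when it wins the multi-objective game. ∎

## 8. The Pisot case

For completeness, we prove the matching positive statement. The method is known and we claim no novelty for it. It combines the discreteness of Pisot sums [G62] with automata that compare discounted sums (cf. [BH14, BCV22, B24]).

**Proposition 8.** *If $\beta$ is Pisot, then realizability and all the problems of Theorem 2 are decidable for arbitrary $\lambda$-automata.*

*Proof.* Consider integer sequences with $|a_i|\le W$, and let $R=W/(\beta-1)$. Put $\rho_0=0$ and $\rho_{n+1}=\beta\rho_n+a_n$. Then

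$$\sum_{i<n}\lambda^ia_i=\lambda^{n-1}\rho_n,$$

and all later terms together have absolute value at most $\lambda^{n-1}R$. So once $|\rho_n|>R$, the whole sum has the sign of $\rho_n$. If this never happens on an infinite sequence, its sum is 0.

Each $\rho_n$ lies in $\mathbb Z[\beta]$. Under the embedding that sends $\beta$ to another conjugate $\beta'$, its modulus is at most $W/(1-|\beta'|)$. A number field has only finitely many algebraic integers with all conjugates below a given bound. So only finitely many values $\rho_n$ can occur in $[-R,R]$, and forward exploration with exact arithmetic computes them.

Hence the sets of sequences with positive, zero or negative discounted sum are effectively regular, or $\omega$-regular for infinite sequences. To compare two runs, apply this to the differences of their weights. To compare a run with a threshold $s/t$, where $t>0$, multiply its weights by $t$ and subtract $s$ from the first.

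Since maxima are attained, each of the conditions $A(z)<\nu$, $A(z)=\nu$, $A(z)>\nu$ and $A(z)\le B(z)$ is expressed by quantifying over runs. By closure under projection and Boolean operations, each defines an effectively regular or $\omega$-regular language. This decides the problems of Theorem 2. Realizability becomes a reachability game on a deterministic automaton for $\{z:A(z)>\nu\}$. ∎

**Corollary 9.** *For every fixed real $\lambda\in(0,1)$, realizability of functional $\lambda$-automata and each problem of Theorem 2 is decidable if and only if $1/\lambda$ is a Pisot number.*

## 9. What remains open

For complete automata, Theorem 2 settles four of the six problems in [B26]. The other two, $E^{\le}$ and $E^{=}$ on infinite words, are settled here only when a transition may be missing. We do not settle the target discounted-sum problem, or multi-objective games with one player or with randomised strategies.

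## References

- **[ABK11]** S. Almagor, U. Boker, O. Kupferman. What's decidable about weighted automata? ATVA 2011.
- **[AFS08]** S. Akiyama, C. Frougny, J. Sakarovitch. Powers of rationals modulo 1 and rational base number systems. *Israel J. Math.* 168, 2008.
- **[B24]** U. Boker. Discounted-sum automata with real-valued discount factors. LICS 2024.
- **[B26]** U. Boker. Discounted-sum automata – reductions between the universality problems. arXiv:2612.01332, 2026.
- **[BCV22]** S. Bansal, S. Chaudhuri, M. Y. Vardi. Comparator automata in quantitative verification. *LMCS* 18(3), 2022.
- **[BGRRV26]** N. Bertrand, P. Ghorpade, S. Rajasekaran, S. Rubin, M. Y. Vardi. The stochastic target discounted-sum problem. arXiv:2609.03670, 2026.
- **[BH14]** U. Boker, T. A. Henzinger. Exact and approximate determinization of discounted-sum automata. *LMCS* 10(1:10), 2014.
- **[BHe23]** U. Boker, G. Hefetz. On the comparison of discounted-sum automata with multiple discount factors. FoSSaCS 2023. arXiv:2301.04086.
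- **[BHO15]** U. Boker, T. A. Henzinger, J. Otop. The target discounted-sum problem. LICS 2015.
- **[CDH10]** K. Chatterjee, L. Doyen, T. A. Henzinger. Quantitative languages. *ACM Trans. Comput. Log.* 11(4), 2010.
- **[DDGRT10]** A. Degorre, L. Doyen, R. Gentilini, J.-F. Raskin, S. Toruńczyk. Energy and mean-payoff games with imperfect information. CSL 2010.
- **[F16]** D.-J. Feng. On the topology of polynomials with bounded integer coefficients. *J. Eur. Math. Soc.* 18, 2016. arXiv:1109.1407.
- **[FGR15]** E. Filiot, R. Gentilini, J.-F. Raskin. Quantitative languages defined by functional automata. *LMCS* 11(3:14), 2015. arXiv:1111.0862.
- **[G62]** A. M. Garsia. Arithmetic properties of Bernoulli convolutions. *Trans. Amer. Math. Soc.* 102, 1962.
- **[M67]** M. L. Minsky. *Computation: Finite and Infinite Machines.* Prentice-Hall, 1967.
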